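# Learning Converges to Bayes–Nash Equilibrium in Asymmetric First-Price Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that independent learners reach the Bayes–Nash equilibrium of the first-price auction with any number of bidders and asymmetric independent priors. We assume bounded densities, together with either a reserve price that binds for every bidder or densities bounded below near zero. Online gradient ascent, using only the minimum bid needed to win, converges in the last iterate from every initial state at a polynomial rate. The equilibrium is also the only correlated equilibrium, so all no-swap-regret dynamics approach it. As a consequence, we obtain a fully polynomial-time approximation scheme (FPTAS) for equilibrium with continuous bids and arbitrary independent priors.

## 1. Introduction

Do bidders who learn in repeated first-price auctions reach equilibrium? Deng, Hu, Lin and Zheng [10] answered this for mean-based learners with fixed values. They left open the standard Bayesian model with asymmetric priors, and wrote that "the existence of simple, convergent learning dynamics appears unlikely in the Bayesian setting with general value distributions."

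### Previous results

**Learning.** The convergence theorems we know of for Bayesian first-price auctions assume identical priors.

- Feng et al. [12] treat two bidders with uniform values after a long exploration phase.
- Ahunbay and Bichler [2] treat no-regret self-play with a strictly concave prior. They also show that other priors admit coarse correlated equilibria far from equilibrium, so low external regret alone is not enough.
- Bichler, Hierhager and Höhener [5] have the strongest result. They prove last-iterate convergence of gradient play when all bidders share one prior, one strategy and one update. They leave independent learning open even for identical priors.

The usual tools, monotonicity and the Minty condition, fail in this game [6].

**Correlated equilibria.** With fixed values, correlated equilibria are mixtures of Nash equilibria [11]. For two symmetric Bayesian bidders, linear programs indicate numerically that correlated equilibria and the limits of gradient ascent approach the equilibrium on fine grids [7].

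**Computation.** With finite bid sets, equilibrium computation is PPAD-hard for subjective priors [14], correlated priors [8], or special tie-breaking rules [9]. Polynomial-time algorithms are known for identical priors [13]. For asymmetric independent priors and uniform tie-breaking, the best general guarantee we know is the scheme of Chen and Peng [9], which is polynomial for each fixed accuracy.

### New results

We remove the symmetry assumptions on both priors and play.

1. Independent gradient learners converge in the last iterate (Theorem 1). With a binding reserve, the algorithm is the existing prior-free, no-regret algorithm of Kumar, Schneider and Sivan [15].
2. The Bayes–Nash equilibrium is the unique correlated equilibrium, with a polynomial stability bound (Theorem 2).
3. An ε-equilibrium of the continuous-bid auction can be computed in time polynomial in the number of bidders and 1/ε, for all independent priors (Theorem 3).

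### The idea

The following calculation is only motivation. Let $\varphi_i(b)$ be the equilibrium inverse bid function and $H_i(b)$ the equilibrium winning probability. For any other inverse bid functions $\theta_i(b)$, put
$$x_i=F_i(\theta_i)/F_i(\varphi_i),\qquad Y_i=\prod_{j\ne i}x_j ,$$
where $F_i$ is bidder $i$'s prior. Bidder $i$ wins with probability $W_i=H_iY_i$. Her marginal gain from raising the bid, $A_i=(\theta_i-b)W_i'-W_i$, satisfies
$$\frac{(x_i-1)A_i}{(\theta_i-b)H_i}=(x_i-1)Y_i'+Y_i(x_i-1)\Big(\frac1{\varphi_i-b}-\frac1{\theta_i-b}\Big).$$
The last term is nonnegative. The first terms sum to a total derivative:
$$\sum_i(x_i-1)Y_i'=\Big((n-1)\prod_jx_j-\sum_iY_i\Big)'.$$
So the interaction between bidders integrates to a boundary term. The multiplier of $A_i$ depends only on bidder $i$'s own strategy. It therefore gives both a Lyapunov function and a deviation from a correlated recommendation.

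## 2. Model and theorems

There are $n\ge2$ bidders with independent values $v_i\in[0,1]$. Each distribution function $F_i$ is $L$-Lipschitz on $[0,1]$, where $L\ge1$. There may be an atom at $0$, and a bidder with value $0$ stays out. This covers reserve prices: subtract the reserve from values and bids, and replace negative values by $0$. The highest bidder wins and pays her bid. Ties are broken by a uniformly random priority order.

Theorems 1 and 2 assume one of two conditions. Both allow different supports and gaps in the supports.

- **(R) Reserve.** $p:=\prod_iF_i(0)>0$. In this case put $\nu=0$.
- **(T) Textbook model.** For all $i$, $F_i(0)=0$ and $F_i'\ge1/L$ almost everywhere on $[0,1/L]$. In this case put $\nu=n-1$ and $p=L^{-2\nu}$.

A *strategy* is a nondecreasing map $\beta_i:(0,1]\to[0,1]$ with $\beta_i(v)\le v$. Given a profile $\beta$, let $W_i(b)$ be the probability that $i$ wins with bid $b$, and let $U_i(\beta)$ be her expected payoff. Define
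$$\operatorname{gap}(\beta)=\max_i\Big(\mathbb E\sup_{b\ge0}(v_i-b)W_i(b)-U_i(\beta)\Big),$$
$$\operatorname{dist}(\beta,\beta')=\sum_i\mathbb E\big[|\beta_i(v_i)-\beta_i'(v_i)|;\ v_i>0\big].$$
A *Bayes–Nash equilibrium* is a profile with gap $0$. Section 6 constructs one, $\beta^{\rm eq}$, which is unique by Theorem 2. Put
$$\operatorname{err}(\beta)=\operatorname{gap}(\beta)+\operatorname{dist}(\beta,\beta^{\rm eq}).$$

**Grid strategies.** Let $h=1/K$ and $b_k=kh$. A grid strategy is a vector of thresholds in
$$\Theta=\{\theta\in\mathbb R^K:\ \theta_0\le\dots\le\theta_{K-1}\le1,\ \ \theta_k\ge b_{k+1}\}.$$
Values in $(\theta_{k-1},\theta_k]$ bid $b_k$, where $\theta_{-1}=0$. For a profile $\theta\in\Theta^n$, put $G_{ik}=F_i(\theta_{ik})$ and $G_{iK}=1$. Conditioning on bidder $i$'s random priority gives
$$W_{ik}:=W_i(b_k)=\int_0^1\prod_{j\ne i}\big((1-z)G_{j,k-1}+zG_{jk}\big)\,dz. \tag{1}$$
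Under (T) we have $F_j(v)\ge v/L^2$. So under either condition,
$$W_{i,k+1}\ge\prod_{j\ne i}G_{jk}\ge p\,b_{k+1}^\nu. \tag{2}$$
The gain to value $v$ from raising its bid from $b_k$ to $b_{k+1}$ is
$$A_{ik}(v)=(v-b_{k+1})W_{i,k+1}-(v-b_k)W_{ik}.$$
This is nondecreasing in $v$. Telescoping gives
$$U_i(\theta_i',\theta_{-i})-U_i(\theta)=\sum_k\int_{\theta'_{ik}}^{\theta_{ik}}A_{ik}\,dF_i. \tag{3}$$

**The algorithm GA($m$).** Each round has fresh values. After the round, bidder $i$ learns the minimum bid with which she would have won. Let $w_{ik}\in\{0,1\}$ indicate whether $b_k$ would have won, and put
$$g_{ik}=(\theta_{ik}-b_{k+1})w_{i,k+1}-(\theta_{ik}-b_k)w_{ik}.$$
She replaces $\theta_{ik}$ by $\theta_{ik}-\eta_tg_{ik}/(k+1)^m$. She then projects onto $\Theta$ in the norm $\|y\|_m^2=\sum_k(k+1)^my_k^2$.

GA(0) is the prior-free algorithm of [15]. For $m>0$, steps are relatively larger at low bids, which rarely win.

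For $\varepsilon\in(0,1)$, put
$$\delta=\big(\varepsilon p/(nL)\big)^C.$$
Here $C$ is a sufficiently large constant. It is absolute under (R), and depends only on $n$ and $L$ under (T).

**Theorem 1 (learning).** *Assume (R) or (T). Let every bidder run GA($m$) from arbitrary initial thresholds.*

*(a) If $m=\nu$, $h\le\delta$ and $\eta_t=\eta\le\delta$, then $\mathbb E\operatorname{err}(\theta^t)\le\varepsilon$ for every $t\ge1/(\delta\eta h^{\nu+1})$.*

*(b) Let $m=\nu$, and halve the mesh on a fixed schedule, keeping the current strategies. If $h_t\to0$, $\sum_t\eta_th_t^{\nu+1}=\infty$ and $\sum_t\eta_t^2<\infty$, then $\operatorname{err}(\theta^t)\to0$ almost surely.*

*(c) If $m=0$, $h\le\delta$ and $\eta_t=\eta\le\delta$, then $\frac1T\sum_{t<T}\mathbb E\operatorname{err}(\theta^t)\le\varepsilon$ for every $T\ge1/(\delta\eta h)$.*

In (b), one can take $\eta_t=t^{-2/3}$ and $h_t^{\nu+1}$ of order $t^{-1/3}$. This requires no knowledge of the priors.

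If neither (R) nor (T) holds, let each learner stay out with probability $\varepsilon$. Then (R) holds with $p\ge\varepsilon^n$, and (a) gives expected gap at most $2\varepsilon$ in the original auction.

A *$\delta$-correlated equilibrium* is a distribution over strategy profiles, independent of the values, in which no bidder gains more than $\delta$ by applying a measurable map to her recommended strategy. On a grid, both recommendations and deviations lie in $\Theta$. This is the strategic-form notion. Unlike the signals in [4], recommendations reveal nothing about rivals' values.

**Theorem 2 (correlated equilibria).** *Assume (R) or (T). If $h\le\delta$, every $\delta$-correlated equilibrium on the grid has $\mathbb E\operatorname{err}(\theta)\le\varepsilon$. With continuous bids, every exact correlated equilibrium has $\operatorname{dist}(\beta,\beta^{\rm eq})=0$ almost surely.*

In particular, on such a grid, any sequence of play in which each bidder has average swap regret at most $\delta$ over strategies has average error at most $\varepsilon$.

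**Theorem 3 (computation).** *Consider $n$ arbitrary independent value distributions on $[0,1]$, with continuous bids, no reserve and uniform tie-breaking. Suppose their distribution functions can be queried at rational points and return rationals. A deterministic algorithm computes a profile of bidding rules in which no value overbids and every value's bid is an $\varepsilon$-best response. Its running time is polynomial in $n$, $1/\varepsilon$ and the bit length of the answers. The rules are pure if the distributions are atomless.*

**Scope.** We have not optimized the exponents. We do not decide whether mean-based algorithms converge in the Bayesian model. Theorem 3 does not cover an arbitrary coarse bid set supplied as input.

## 3. A reference profile

Fix $\mu\in(0,1/2)$, and put
$$q=\prod_iF_i(\mu)>0,\qquad s=\mu q/2.$$
We use the conventions $F_i(\infty)=1$ and $1/\infty=0$. The next lemma solves the classical equilibrium equations, stopping short of their singularity. The backward shooting argument follows Lebrun [16].

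**Lemma 4.** *There are nondecreasing functions $\varphi_i:[0,\infty)\to[\mu,1]\cup\{\infty\}$ with $\varphi_i(1)=\infty$ such that*
$$G_i^*=F_i\circ\varphi_i,\qquad H_i=\prod_{j\ne i}G_j^*,\qquad\rho_i(b)=\frac1{\varphi_i(b)-b}$$
*satisfy:*

*(a) $(\varphi_i(b)-b)H_i(b)\ge2s$;*

*(b) $\log H_i(b)=-\int_b^\infty\rho_i$;*

*(c) $\varphi_i(0)\le2\mu$ for all $i$ except possibly one index $i_0$.*

*Proof.* First suppose the $F_i$ are smooth with positive densities $f_i$. Put
$$\Lambda=\frac1{n-1}\sum_j\rho_j,\qquad\sigma_i=\Lambda-\rho_i,$$
so that $\sum_i\sigma_i=\Lambda$. For $\bar b\in[0,1)$, solve
$$\varphi_i'=\sigma_iF_i(\varphi_i)/f_i(\varphi_i),\qquad\varphi_i(\bar b)=1$$
backward in $b$, in the domain where all $\varphi_i>\max(b,0)$. Then $(\log G_i^*)'=\sigma_i$ and $(\log H_i)'=\rho_i$.

We claim that all $\sigma_i$ stay positive. They are positive at $\bar b$. We have $\rho_j'=\rho_j^2(1-\varphi_j')$, so wherever all $\sigma_j\ge0$,
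$$\Lambda'\le\frac1{n-1}\sum_j\rho_j^2=\Lambda^2-\frac1{n-1}\sum_j\rho_j\sigma_j<\Lambda^2. \tag{4}$$
At the largest $b$ where some $\sigma_i$ vanishes, we would have $\rho_i'=\Lambda^2$ and hence $\sigma_i'<0$. This contradicts $\sigma_i>0$ to the right of $b$.

Thus each $\varphi_i$ increases. So does $(\varphi_i-b)H_i$, whose derivative is $\varphi_i'H_i$.

Let $I$ be the set of $\bar b$ for which the solution exists on $[0,\bar b]$ and $\min_i\varphi_i(0)>\mu$. This set contains $0$ and is relatively open. For $\bar b\in I$,
$$(\varphi_i-b)H_i\ge\varphi_i(0)H_i(0)\ge\mu q.$$
These trajectories therefore lie in one compact subset of the domain, and $\sup I\le1-\mu q$. By continuous dependence, the solution for $\bar b=\sup I$ exists on $[0,\bar b]$ and satisfies (a). Since $\sup I\notin I$, it has $\min_i\varphi_i(0)=\mu$. Setting $\varphi_i=\infty$ beyond $\bar b$ gives (b).

At $b=0$ we have $\max_j\rho_j=1/\mu<\Lambda$. Hence $\sum_j(1/\mu-\rho_j)<1/\mu$, and at most one $\rho_j$ is below $1/(2\mu)$. This proves (c).

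For general priors, reflect and mollify the densities and mix in a little of the uniform distribution. The resulting smooth priors converge uniformly to the $F_i$. If (T) holds, they eventually satisfy (T) with $2L$ in place of $L$. By Helly's theorem, a subsequence of their solutions converges pointwise. Properties (a)–(c) pass to the limit, using dominated convergence for (b). ∎

By (a) and (b), $\log\prod_iG_i^*=\frac1{n-1}\sum_i\log H_i$ is $1/s$-Lipschitz. Also $\prod_iG_i^*(0)\ge q$. Almost everywhere,
$$\frac{\partial}{\partial b}\big[(v-b)H_i(b)\big]=H_i(b)\Big(\frac{v-b}{\varphi_i(b)-b}-1\Big). \tag{5}$$

Define the *reference profile* by $\beta_i^*(v)=\inf\{b\ge0:\varphi_i(b)\ge v\}$. By (5), this bid maximizes $(v-b)H_i(b)$. The probability that $i$ stays out or bids at most $b$ is $G_i^*(b)$. In particular, reference bids have no atoms except at $0$.

**Lemma 5.** *If $\operatorname{dist}(\beta,\beta^*)\le y^3$ with $y>0$, then $\operatorname{gap}(\beta)\le7nL(y+\mu)$.*

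*Proof.* We may assume $y\le1$. Put $d=y^2$ and $U_i^*(v)=\max_b(v-b)H_i(b)$. By Markov's inequality, outside an event of probability at most $y$, every bid is within $d$ of its reference bid. Hence $W_i(b)\le H_i(b+d)+y$, and no bid gives value $v$ more than $U_i^*(v)+d+y$.

Let $E$ be the event that, for some participant $j$, the highest rival reference bid $B$ lies in $[\beta_j^*,\beta_j^*+2d]$. Outside these two events, the highest reference bidder also wins under $\beta$. Payoffs are nonnegative, so
$$U_i(\beta)\ge\mathbb EU_i^*(v_i)-d-y-\Pr(E).$$
We bound $\Pr(E)$ in three cases.

- Exact ties occur only at $0$, almost surely. By Lemma 4(c), they have probability at most $2nL\mu$.
- If $v_j-\beta_j^*\le y$, then $v_j\in[B-2d,B+y]$. By independence, this has probability at most $3Ly$ for each $j$.
- If $v_j-\beta_j^*>y$, optimality gives $(v_j-\beta_j^*)\big(H_j(\beta_j^*+2d)-H_j(\beta_j^*)\big)\le2d$. This case, without an exact tie, has probability at most $2y$ for each $j$.

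Thus the gap is at most $4y+5nLy+2nL\mu$. ∎

## 4. The main inequality

Assume $h\le s$. Define
$$u_{ik}(v)=(v-b_k)H_i(b_k),\qquad r_{ik}(v)=\max\{u_{ik}(v),s\}.$$
There is a unique $\hat\tau_{ik}\in[b_{k+1},\infty]$ such that, for all $v$,
$$u_{i,k+1}(v)-u_{ik}(v)=hH_i(b_{k+1})\Big(\frac{v-b_k}{\hat\tau_{ik}-b_k}-1\Big). \tag{6}$$
By (5), $\varphi_i(b_k)\le\hat\tau_{ik}\le\varphi_i(b_{k+1})$. In particular, $u_{ik}(\hat\tau_{ik})\ge2s$.

Put $\tau_{ik}=\min\{\hat\tau_{ik},1\}$, $a_{ik}=F_i(\tau_{ik})$ and $a_{i,-1}=G_i^*(0)$. Then $\tau_i\in\Theta$, its bids are within $h$ of $\beta_i^*$, and
$$G_i^*(b_k)\le a_{ik}\le G_i^*(b_{k+1}). \tag{7}$$
For a profile $\theta\in\Theta^n$, put
$$x_{ik}=G_{ik}/a_{ik},\qquad X_k=\prod_ix_{ik},\qquad Y_{ik}=W_{ik}/H_i(b_k).$$
Note that $x_{i,K-1}=1$.

**Lemma 6.** *For $v\in[b_k,1]$, let $R=A_{ik}(v)-r_{ik}(v)(Y_{i,k+1}-Y_{ik})$. Then $R\le0$ if $v\le\tau_{ik}$, and $R\ge0$ otherwise. Moreover,*
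$$|R|\ge\frac h2\,W_{i,k+1}\frac{|v-\tau_{ik}|}{\tau_{ik}-b_k}.$$

*Proof.* Drop the index $i$. Since $A_k=u_{k+1}Y_{k+1}-u_kY_k$, equation (6) gives, for all real $v$,
$$A_k(v)-u_k(v)(Y_{k+1}-Y_k)=hW_{k+1}\Big(\frac{v-b_k}{\hat\tau_k-b_k}-1\Big).$$
This proves the claim when $u_k(v)\ge s$.

Otherwise, choose $\bar v>v$ with $u_k(\bar v)=s$. Then $\bar v-b_k\le(\hat\tau_k-b_k)/2$, so $v\le\tau_k$. Using $A_k(v)\le A_k(\bar v)$ and the identity at $\bar v$, we get $R\le-hW_{k+1}/2$. ∎

The next lemma is the discrete form of the total derivative in the introduction. It holds however irregular $\theta$ is.

**Lemma 7.** *For $0\le l<K$, put*
$$S_l=\sum_i\sum_{k=l}^{K-1}(x_{ik}-1)(Y_{i,k+1}-Y_{ik}),\qquad B_l=1-X_{l-1}+\sum_i(x_{i,l-1}-1)Y_{il}.$$
*Then $S_l\ge-B_l-4nh/(sq)$. Moreover, $B_0\le\min\{1,\ 2nL\mu/q\}$.*

*Proof.* Summation by parts gives
$$S_l=-\sum_i(x_{i,l-1}-1)Y_{il}-\sum_{k=l}^{K-1}\sum_iY_{ik}(x_{ik}-x_{i,k-1}).$$
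Define
$$\tilde Y_{ik}=\int_0^1\prod_{j\ne i}\big((1-z)x_{j,k-1}+zx_{jk}\big)\,dz.$$
By the fundamental theorem of calculus,
$$\sum_i\tilde Y_{ik}(x_{ik}-x_{i,k-1})=X_k-X_{k-1}.$$
So with $\tilde Y$ in place of $Y$, the double sum equals $1-X_{l-1}$.

By (1), (7) and the Lipschitz bound on $\log\prod_jG_j^*$, the numbers $Y_{ik}$ and $\tilde Y_{ik}$ differ by a factor of at most $e^{h/s}$. Hence
$$|Y_{ik}-\tilde Y_{ik}|\le\frac{2h}{sH_i(0)}. \tag{8}$$
Both $G_{ik}$ and $1/a_{ik}$ are monotone in $k$, so $\sum_k|x_{ik}-x_{i,k-1}|\le2/G_i^*(0)$. The replacement therefore costs at most $4nh/(sq)$.

For the last claim, write $x_i=x_{i,-1}\in[0,1]$. By (1), $Y_{i0}\ge\prod_{j\ne i}x_j$. Thus
$$B_0\le1-\prod_ix_i-\sum_i(1-x_i)\prod_{j\ne i}x_j.$$
This is the probability of at least two failures in independent trials with success probabilities $x_i$. It is at most $1$, and at most $\sum_{i\ne i_0}(1-x_i)\le2nL\mu/q$. ∎

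Call weights $0<\chi_0\le\dots\le\chi_{K-1}=1$ *valid* if $\chi_k/a_{ik}$ is nonincreasing in $k$ for every $i$. The constant weights $1$ are valid. Given valid weights, put
$$N_{ik}(v)=\chi_k\big(F_i(v)/a_{ik}-1\big).$$
Since $a_{i,K-1}=1$, validity gives
$$N_{i,k+1}\le N_{ik},\qquad|F_i(v)-a_{ik}|\le|N_{ik}(v)|\le|F_i(v)-a_{ik}|/q. \tag{9}$$

Call an array of values $v_{ik}\in[b_k,1]$ *admissible for $\theta$* if each $F_i(v_{ik})$ lies between $G_{ik}$ and $(G_{ik}+a_{ik})/2$. For example, $v=\theta$ is admissible. Define
$$\mathcal D(\theta,v)=\sum_{i,k}\frac{N_{ik}(\theta_{ik})A_{ik}(v_{ik})}{r_{ik}(v_{ik})},$$
$$\mathcal E(\theta,v)=\frac h2\sum_{i,k}W_{i,k+1}\frac{|N_{ik}(\theta_{ik})|\,|v_{ik}-\tau_{ik}|}{r_{ik}(v_{ik})(\tau_{ik}-b_k)}.$$

**Proposition 8.** *Assume (R) or (T), and let $\xi\in(0,1)$. One can choose $\mu\le\xi$ with $s\ge(\xi p/(nL))^{C_0}$ so that the following holds. For every $h\le h_0:=\xi sq/(12n)$, there are valid weights such that*
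$$\mathcal D(\theta,v)\ge\tfrac12\mathcal E(\theta,v)-\xi$$
*for all $\theta\in\Theta^n$ and all admissible $v$. The weights have the form $\chi_k=\chi(b_k)$ for a Lipschitz function $\chi$ independent of $h$. The constant $C_0$ is absolute under (R), and depends only on $n,L$ under (T).*

*Proof under (R).* If $N_{ik}(\theta_{ik})\ne0$, it has the sign of $v_{ik}-\tau_{ik}$. So for any valid weights, Lemma 6 gives
$$\mathcal D\ge\mathcal E+\chi_0S_0+\sum_{l=1}^{K-1}(\chi_l-\chi_{l-1})S_l. \tag{10}$$
Under (R) we have $q\ge p$. Take $\chi\equiv1$ and $\mu=\xi p/(4nL)$. Lemma 7 gives $S_0\ge-\xi$. ∎

## 5. Proof of Proposition 8 under (T)

Without a reserve, $B_0$ need not be small. We therefore use weights that are small near $0$ and grow slowly.

In this section, $c$, $C$ and the constants implicit in $\asymp$ are positive and depend only on $n$ and $L$.

**Step 1: estimates on the reference profile.** We claim there is a constant $b^\circ>0$ such that, for $\mu\le b^\circ$ and $0\le b\le b'\le b^\circ$,
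$$\begin{gathered}\varphi_i(b)\asymp\varphi_i(b)-b\asymp G_i^*(b)\asymp b+\mu,\qquad\varphi_i(b)\le\frac1{2L},\\ \varphi_i(b')-\varphi_i(b)\ge c(b'-b).\end{gathered} \tag{11}$$
It suffices to prove this for the smooth solutions in Lemma 4, because the estimates survive pointwise limits.

On $[0,\bar b]$, condition (T) gives $G_i^*\asymp\varphi_i$. If $G_i^*/G_j^*$ exceeded a large constant, then $\varphi_i>\varphi_j$, and so
$$\big(\log(G_i^*/G_j^*)\big)'=\rho_j-\rho_i>0.$$
The ratio would keep increasing up to $\bar b$, where it equals $1$. Hence $\varphi_i\asymp\varphi_j$.

The value $v=\varphi_i(b)$ prefers $b$ to $v/2$. Therefore
$$(v-b)H_i(b)\ge\frac v2\prod_{j\ne i}F_j(v/2)\ge cv^n.$$
Since $H_i(b)\le Cv^{n-1}$, we get $\varphi_i-b\asymp\varphi_i\asymp1/\Lambda$.

It follows that $(G_i^*)'\le\Lambda G_i^*\le C$. Together with $G_i^*(0)\le C\mu$ and $\varphi_i\ge\max(b,\mu)$, this gives $\varphi_i\asymp b+\mu$. We can therefore choose $b^\circ$ so that $3b^\circ<\bar b$ and $\varphi_i\le1/(2L)$ on $[0,3b^\circ]$ whenever $\mu\le b^\circ$.

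On this interval, $\varphi_i'\asymp y_i:=\sigma_i/\Lambda\in(0,1)$. By (4), $\Lambda'\le(1-c_1)\Lambda^2$ for a constant $c_1>0$. Since $1-y_i=\rho_i/\Lambda$,
$$\big(\log(1-y_i)\big)'=\rho_i(1-\varphi_i')-\Lambda'/\Lambda\ge\Lambda(c_1-Cy_i).$$
Suppose $y_i(b)$ were below a sufficiently small constant at some $b\le b^\circ$. Then $y_i$ would decrease throughout $[b,2b+\mu]$. On that interval, $\log(1-y_i)$ would increase by at least $(c_1/2)\int_b^{2b+\mu}\Lambda\ge c$. This would make $y_i$ negative, a contradiction. So $\varphi_i'\ge c$ on $[0,b^\circ]$, which proves (11).

**Step 2: the weights.** Let $\alpha\in(0,1)$ be a small constant. Put
$$b_*=b^\circ/2,\qquad\mu=\frac{b_*}4\Big(\frac\xi2\Big)^{1/\alpha},\qquad\chi(b)=\min\Big\{1,\frac{\max(b,2\mu)}{b_*}\Big\}^\alpha.$$
Then $\chi_0\le\xi/2$. The required lower bound on $s$ follows from $q\ge(\mu/L^2)^n$.

Call $l$ *active* if $\chi_l>\chi_{l-1}$. Since $h\le\mu$, an active $l$ satisfies $\mu\le b_{l-1}$ and $b_{l+1}\le b^\circ$. Also,
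$$\chi_l/\chi_{l-1}\le1+\alpha h/b_{l-1}. \tag{12}$$
By (11), $\tau_{ik}\asymp a_{ik}\asymp b_l$ for $k\in\{l-1,l\}$.

By (5), $\tau_{il}$ is the mean of $\varphi_i$ on $[b_l,b_{l+1}]$ with respect to $dH_i$. The density $\rho_iH_i$ varies by at most a constant factor there. So (11) gives
$$\tau_{il}-\tau_{i,l-1}\ge\tau_{il}-\varphi_i(b_l)\ge ch.$$
By (T), $a_{il}/a_{i,l-1}\ge1+ch/b_{l-1}$. Comparing with (12) shows that the weights are valid for small $\alpha$.

**Step 3: absorbing the boundary terms.** Put
$$Q_k=X_k\sum_i(1-1/x_{ik})^2.$$
Let $l$ be active and $k\in\{l-1,l\}$. Since $\theta_{ik}\ge b_{k+1}$, we have $x_{ik}\ge c$. We also have
$$W_{i,k+1}\ge H_i(b_k)X_k/x_{ik},$$
$$r_{ik}(v_{ik})\le H_i(b_k)\big(\tau_{ik}+|v_{ik}-\tau_{ik}|\big),$$
$$|v_{ik}-\tau_{ik}|\ge|G_{ik}-a_{ik}|/(2L)\ge c\,\tau_{ik}|x_{ik}-1|.$$
These follow, respectively, from (2) and (7), from $s\le u_{ik}(\tau_{ik})$, and from admissibility. Together they show that the terms of $\mathcal E$ with index $k$ sum to at least $ch\chi_kQ_k/b_k$. By (12),
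$$\sum_{l\text{ active}}(\chi_l-\chi_{l-1})(Q_{l-1}+Q_l)\le C\alpha\,\mathcal E. \tag{13}$$

Let $\tilde B_l$ be $B_l$ with $\tilde Y$ in place of $Y$. By (8), $B_l\le\tilde B_l+2nh/(sq)$. We claim that for active $l$,
$$\tilde B_l\le C(Q_{l-1}+Q_l). \tag{14}$$
Since $G_{i,l-1}\le G_{il}$, we have $c\le x_{i,l-1}\le Cx_{il}$.

- If all $x_{il}\le2$, all variables lie in a fixed compact subset of $(0,\infty)$. The polynomial $\tilde B_l$ vanishes, together with its gradient, when every variable equals $1$. Taylor's theorem gives (14).
- If some $x_{il}>2$, then $Q_l\ge X_l/4$. Also $\tilde B_l\le1+\sum_ix_{i,l-1}\tilde Y_{il}\le CX_l$. Again (14) follows.

Combining (10), Lemma 7, (13) and (14) gives
$$\mathcal D\ge(1-C\alpha)\mathcal E-\chi_0-6nh/(sq).$$
For small $\alpha$, this is at least $\mathcal E/2-\xi$. ∎

## 6. The Lyapunov function and the equilibrium

Fix $\xi$, take the objects from Proposition 8, and assume $h\le h_0$. Define
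$$\psi_{ik}=N_{ik}/r_{ik},\qquad\Psi_{ik}(v)=\int_{\tau_{ik}}^v\psi_{ik}\ \ge0,\qquad M=2L/s^3,$$
$$V_m(\theta)=h\sum_{i,k}b_{k+1}^m\Psi_{ik}(\theta_{ik}),\qquad\Delta(\theta)=h\sum_{i,k}b_{k+1}^\nu(G_{ik}-a_{ik})^2.$$
Write $\psi_i(\theta_i)$ for the vector $(\psi_{ik}(\theta_{ik}))_k$.

**Lemma 9.**

*(a) Each $\psi_{ik}$ is $M$-Lipschitz and bounded by $M$ on $[0,1]$. Hence $0\le V_m\le nM$.*

*(b) If $\theta_i\in\Theta$, then $\theta_i-\psi_i(\theta_i)/M\in\Theta$.*

*(c) We have $\Delta\le2LV_\nu$ and $\mathcal E(\theta,\theta)\ge pV_\nu/2$. For every admissible $v$, we have $\mathcal E(\theta,v)\ge p\Delta/(4L)$.*

*Proof.* Drop the index $i$.

(a) The function $N_k$ is $L/q$-Lipschitz and bounded by $1/q$. The function $r_k$ is $1$-Lipschitz with values in $[s,1]$. Finally, $s\le q$.

(b) By (6), $N_k(r_{k+1}-r_k)\ge0$. With (9), this gives
$$\psi_{k+1}\le N_k/r_{k+1}\le\psi_k.$$
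So $v-\psi_k(v)/M$ is nondecreasing in both $v$ and $k$, and the order of the thresholds is preserved. Their bounds are preserved because $\psi_k(b_{k+1})\le0\le\psi_k(1)$.

(c) By (9), $|\psi_k|\ge|F-a_k|$. Since $F$ is $L$-Lipschitz, $\Psi_k(\theta_k)\ge(G_k-a_k)^2/(2L)$. This proves the first inequality.

Next,
$$\Psi_k(\theta_k)\le\frac{|N_k(\theta_k)|\,|\theta_k-\tau_k|}{\min\{r_k(\theta_k),r_k(\tau_k)\}}.$$
The denominator is at least $r_k(\theta_k)(\tau_k-b_k)$. This is immediate if $\theta_k\le\tau_k$. Otherwise it follows from $r_k(\theta_k)(\tau_k-b_k)=r_k(\tau_k)(\theta_k-b_k)$. Now (2) gives the second inequality.

The third follows from (2), (9) and $|v_k-\tau_k|\ge|G_k-a_k|/(2L)$. ∎

**Lemma 10.** *There is a Bayes–Nash equilibrium $\beta^{\rm eq}$ such that, for every $\xi$, every $h\le h_0$ and every $\theta\in\Theta^n$,*
$$\operatorname{err}(\theta)\le20n^2L\,\big(\Delta(\theta)+8L\xi/p\big)^{1/(3\nu+6)}. \tag{15}$$

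*Proof.* The bids of $\tau_i$ are within $h$ of $\beta_i^*$. Therefore
$$\operatorname{dist}(\theta,\beta^*)\le nh+h\sum_{i,k}|G_{ik}-a_{ik}|\le nh+2n\Delta^{1/(\nu+2)}. \tag{16}$$
For the last step, bound each term with $b_{k+1}\le\Delta^{1/(\nu+2)}$ by $1$, and apply Cauchy–Schwarz to the rest.

Let $\Pi$ be Euclidean projection onto $\Theta^n$. By Brouwer's theorem, the map $\theta\mapsto\Pi\big(\theta-(A_{ik}(\theta_{ik}))_{i,k}\big)$ has a fixed point $\theta^h$, chosen independently of $\xi$. It satisfies
$$\sum_{i,k}A_{ik}(\theta_{ik}^h)(\theta_{ik}'-\theta_{ik}^h)\ge0\qquad\text{for all }\theta'\in\Theta^n.$$
By Lemma 9(b), $\mathcal D(\theta^h,\theta^h)\le0$. Proposition 8 and Lemma 9(c) then give $\Delta(\theta^h)\le8L\xi/p$.

Put $d_\xi=2n(8L\xi/p)^{1/(\nu+2)}$. Apply (16) to $\theta^h$ and let $h\to0$. This shows that the reference profiles for $\xi$ and $\xi'$ are within distance $d_\xi+d_{\xi'}$. They therefore converge as $\xi\to0$. By Helly's theorem, the limit is represented by a strategy profile $\beta^{\rm eq}$. It satisfies $\operatorname{dist}(\beta^*,\beta^{\rm eq})\le d_\xi$ for every $\xi$, so its gap is $0$ by Lemma 5.

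Finally, let $Z=\Delta(\theta)+8L\xi/p$. If $Z>1$, then (15) is trivial. Otherwise,
$$\operatorname{dist}(\theta,\beta^*)\le3nZ^{1/(\nu+2)},\qquad\operatorname{dist}(\theta,\beta^{\rm eq})\le5nZ^{1/(\nu+2)}.$$
Lemma 5 and $\mu\le Z$ give (15). ∎

**Choice of parameters.** Given $\varepsilon$, choose
$$\xi=\frac p{32L}\Big(\frac\varepsilon{20n^2L}\Big)^{3\nu+6}.$$
By (15) and Jensen's inequality,
$$\mathbb E\Delta\le24L\xi/p\quad\Longrightarrow\quad\mathbb E\operatorname{err}\le\varepsilon. \tag{17}$$
By Proposition 8, we can take the exponent in the definition of $\delta$ large enough that
$$\delta\le\min\{h_0,\ \xi/(4nM)\}.$$

## 7. Proof of Theorem 1

We use the principle that projected gradient steps control any smooth potential whose descent direction is feasible. See [1, 3] for this principle and its use with fixed values. We include the short calculation.

Each realized vector $g_i$ has at most one entry in $(0,1]$, and its other entries are $0$ or $-h$. So $\sum_k|g_{ik}|\le2$ and $\sum_kg_{ik}^2\le2$. Conditional on the past, $\mathbb Eg_{ik}=A_{ik}(\theta_{ik})$.

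Fix a bidder and drop her index. Let $\theta^+$ be her next iterate, and put $\tilde g_k=g_k/(k+1)^m$. Then $\|\tilde g\|_m^2\le2$ and $\|\theta^+-\theta\|_m\le\eta\|\tilde g\|_m$. Test the projection inequality at the feasible point $\theta^+-\psi(\theta^+)/M$. This gives
$$\langle\psi(\theta^+),\theta^+-\theta\rangle_m\le-\eta\langle\psi(\theta^+),\tilde g\rangle_m.$$
Using twice that $\psi$ is $M$-Lipschitz,
$$\begin{aligned}\sum_k(k+1)^m\big(\Psi_k(\theta_k^+)-\Psi_k(\theta_k)\big)&\le\langle\psi(\theta^+),\theta^+-\theta\rangle_m+M\eta^2\\&\le-\eta\sum_k\psi_k(\theta_k)g_k+3M\eta^2.\end{aligned}$$
Multiply by $h^{m+1}$, sum over bidders, and apply Proposition 8. With $\gamma_t=\eta_th^{m+1}$,
$$V_m(\theta^{t+1})\le V_m(\theta^t)-\frac{\gamma_t}2\mathcal E(\theta^t,\theta^t)+\gamma_t(\xi+3nM\eta_t)+e_t. \tag{18}$$
Here $e_t$ is a martingale difference with $|e_t|\le4nM\gamma_t$.

**(a)** Write $\gamma_t=\gamma$. By Lemma 9(c), $\mathcal E\ge pV_\nu/2$. So for $\gamma t\ge1/\delta$,
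$$\mathbb EV_\nu(\theta^t)\le nMe^{-p\gamma t/4}+\frac4p(\xi+3nM\eta)\le\frac4p(\xi+4nM\delta)\le\frac{8\xi}p.$$
Thus $\mathbb E\Delta(\theta^t)\le16L\xi/p$, and (17) applies.

**(c)** Sum (18) with $m=0$. For $\gamma T\ge1/\delta$,
$$\frac1T\sum_{t<T}\mathbb E\,\mathcal E(\theta^t,\theta^t)\le2\Big(\xi+3nM\eta+\frac{nM}{\gamma T}\Big)\le4\xi.$$
The average of $\mathbb E\Delta$ is therefore at most $16L\xi/p$, and (17) applies.

**(b)** Fix any $\xi$, and start at a time after which $h_t\le h_0$ and $\gamma_t\le1$. Constants in $O(\cdot)$ may depend on $\xi$ and the auction.

For $b\in[b_k,b_{k+1}]$, inequality (7) and the Lipschitz continuity of $\chi$ and the $G_j^*$ give, uniformly in $v$,
$$\psi_{ik}(v)=\frac{\chi(b)\big(F_i(v)/G_i^*(b)-1\big)}{\max\{(v-b)H_i(b),s\}}+O(h).$$
The function $\Psi_{ik}$ is the antiderivative of $\psi_{ik}$ whose minimum on $[0,1]$ is zero. Halving the mesh duplicates each threshold, so it changes $V_\nu$ by $O(h)$. These changes are summable over all halvings.

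The series $\sum_te_t$ converges almost surely, because $\sum_t\eta_t^2<\infty$. Writing $V^t=V_\nu(\theta^t)$, we obtain
$$V^{t+1}\le(1-p\gamma_t/4)V^t+\gamma_t\xi+e_t',$$
where $\sum_te_t'$ converges almost surely. Put $R_t=\sum_{u\ge t}e_u'$, which tends to $0$. Then
$$V^{t+1}+R_{t+1}\le\Big(1-\frac{p\gamma_t}4\Big)(V^t+R_t)+\frac{p\gamma_t}4\Big(\frac{4\xi}p+R_t\Big).$$
Since $\sum_t\gamma_t=\infty$, it follows that $\limsup_tV^t\le4\xi/p$ almost surely. Apply Lemma 9(c) and (15), and let $\xi\to0$ along a sequence. ∎

## 8. Proof of Theorem 2

**The deviation.** Fix a bidder and drop her index. For $z\in[F(0),1]$, put
$$F^{-1}(z)=\max\{v\in[0,1]:F(v)=z\},\qquad\bar r_k=r_k\circ F^{-1},\qquad\bar N_k(z)=\chi_k(z/a_k-1).$$
Let $\lambda=sq/2$, and define $T_k(z)$ by the oriented integral equation
$$\int_{T_k(z)}^z\bar r_k=\lambda\bar N_k(z). \tag{19}$$
We have $\bar r_k\ge s$ and $\lambda|\bar N_k(z)|\le s|z-a_k|/2$. So $T_k(z)$ exists and lies between $z$ and $(z+a_k)/2$.

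The map $T_k$ is nondecreasing, because $\int_{a_k}^z\bar r_k-\lambda\bar N_k(z)$ is nondecreasing in $z$.

Also $T_k\le T_{k+1}$. Indeed, $\bar r_{k+1}\ge\bar r_k$ above $a_k$, and $\bar r_{k+1}\le\bar r_k$ below $a_k$. On either side,
$$\int_{T_k(z)}^z\bar r_{k+1}\ge\lambda\bar N_k(z)\ge\lambda\bar N_{k+1}(z)=\int_{T_{k+1}(z)}^z\bar r_{k+1}.$$

Finally, $T_k(G_k)\ge\min\{G_k,a_k\}\ge F(b_{k+1})$. Hence
$$\theta_k'=F^{-1}\big(T_k(G_k)\big)$$
defines a strategy in $\Theta$. It depends only on the bidder's own recommendation.

**Its gain.** If $G_k\ne a_k$, draw $z_k$ between $T_k(G_k)$ and $G_k$ with density proportional to $\bar r_k$, and put $v_k=F^{-1}(z_k)$. Otherwise put $v_k=\theta_k$. Doing this for every bidder gives a random admissible array $v$.

By (3), (19), Proposition 8 and Lemma 9(c), every profile $\theta$ satisfies
$$\sum_i\big(U_i(\theta_i',\theta_{-i})-U_i(\theta)\big)=\lambda\,\mathbb E_v\mathcal D(\theta,v)\ge\lambda\Big(\frac{p\Delta(\theta)}{8L}-\xi\Big).$$
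In a $\delta$-correlated equilibrium, the left side has expectation at most $n\delta\le\lambda\xi$. Thus $\mathbb E\Delta\le16L\xi/p$, and (17) proves the first claim.

**Continuous bids.** Consider an exact correlated equilibrium. We first show that ties for the highest bid have probability zero.

Let $B$ be the highest bid of $i$'s rivals. Consider the deviation $v\mapsto\min\{v,\beta_i(v)+h\}$, and let $h\to0$. Since this deviation is not profitable,
$$\mathbb E\big[(v_i-\beta_i(v_i));\ v_i>0,\ \beta_i(v_i)=B\big]=0.$$
So, almost surely, such a tie requires $v_i=B>0$. This has probability zero, because $v_i$ is independent of $B$ and has no positive atoms.

Now round every recommended bid down to the grid. Any deviation in the rounded game can be imitated in the original game by bidding $h$ more, capped at the value. The imitation loses at most $h$. Since there are no ties, the payoffs from following the rounded recommendations converge to the original payoffs as $h\to0$.

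The rounded distribution is therefore an $o(1)$-correlated equilibrium. The first claim gives $\mathbb E\operatorname{dist}(\beta,\beta^{\rm eq})=0$. ∎

## 9. Proof of Theorem 3

**Auctions satisfying (R).** Run GA(0) with the exact expected gradients $A_{ik}(\theta_{ik})$. The proof of Theorem 1(a) applies with $e_t=0$.

Formula (1) is the integral of a univariate polynomial, and the projection is a convex quadratic program. So each step takes polynomial time. After each step, round every threshold up to a multiple of $2^{-J}$, where $nM2^{-J}\le\eta h\xi$. This preserves feasibility and adds at most $\gamma\xi$ to (18). We then get $\Delta\le24L\xi/p$, which suffices for (17).

Thus a profile with gap at most $\varepsilon$ can be computed in time polynomial in $n,L,1/p,1/\varepsilon$ and the input bit length. It remains to reduce arbitrary priors to this case, with $L$ and $1/p$ polynomially bounded.

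**Smoothing.** Let $\omega=1/\lceil(13n/\varepsilon)^2\rceil$. Let $\hat F_i$ be the piecewise linear function on $[0,1]$ with $\hat F_i(j\omega)=F_i((j+1)\omega)$. Then
$$F_i(v)\le\hat F_i(v)\le F_i(v+2\omega).$$
Put $\tilde F_i=\max\{\hat F_i,\omega\}$. This distribution function is $1/\omega$-Lipschitz on $[0,1]$.

Bidder $i$ computes her quantile $z_i$, which is uniform on $[0,1]$. It equals $F_i(v_i)$, except that she randomizes it within an atom. She then uses the proxy value
$$\tilde v_i=\min\{v\ge0:\tilde F_i(v)\ge z_i\}.$$
This has distribution $\tilde F_i$ and satisfies $\tilde v_i\le v_i$. Unless $z_i\le\omega$, it also satisfies $\tilde v_i\ge v_i-2\omega$. Hence $\mathbb E(v_i-\tilde v_i)\le3\omega$.

**An artificial reserve.** Put $P(r)=\prod_i\tilde F_i(r)$. If $P(\omega)\ge\omega^2$, take $r=\omega$. Otherwise, use bisection to find $r>\omega$ with $\omega^2\le P(r)\le2\omega^2$.

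The auction with values $(\tilde v_i-r)_+$ satisfies (R), with $L=1/\omega$ and $p\ge\omega^2$. Compute a profile $\beta$ with gap at most $\omega$ in that auction. In the original auction, let bidder $i$ bid $r+\beta_i(\tilde v_i-r)$ if $\tilde v_i>r$, and $0$ otherwise.

First evaluate payoffs at the proxy values. Bids of at least $r$ earn exactly what they earn in the shifted auction. Bids below $r$ win with probability at most $w=\prod_{j\ne i}\tilde F_j(r)$.

- If $r=\omega$, such a bid earns at most $(\tilde v_i-r)_+w+\omega$. This exceeds the best payoff in the shifted auction by at most $\omega$.
- If $r>\omega$, then $w=P(r)/\tilde F_i(r)\le2\omega$.

So each bidder's expected regret is at most $3\omega$ at the proxy values. Passing to the true values raises the best attainable payoff by at most $v_i-\tilde v_i$, and does not lower the actual payoff. The expected regret is therefore at most $6\omega$.

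**A guarantee for every value.** Against any opposing profile, the best multiple of $\omega$ in $[0,v]$ is an $\omega$-best response for value $v$. To see this, replace any bid by the next strictly larger multiple of $\omega$, or by $0$ if that multiple exceeds $v$.

Compute the winning probabilities of these multiples against the profile just constructed. Whenever a prescribed bid is more than $\sqrt\omega$ worse than the best such multiple, use that multiple instead.

By Markov's inequality, each bidder changes her bid with probability at most $6\sqrt\omega$. Every winning probability therefore changes by at most $6n\sqrt\omega$. Every value now has regret at most
$$\sqrt\omega+\omega+12n\sqrt\omega\le13n\sqrt\omega\le\varepsilon.$$
The resulting rules have polynomial-size descriptions, never overbid, and randomize only within atoms. ∎
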